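\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\im}{\mathrm{Im}\,}
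\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[A characterization of Oeljeklaus-Toma manifolds]{The Chern-Ricci flow and a characterization of Oeljeklaus-Toma manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E30, 53C55, 32J18, 32Q30, 53C12}
\keywords{Chern-Ricci flow, Oeljeklaus-Toma manifold, abundance, uniformization, Riemannian foliation}

\begin{abstract}
We determine the structure of the compact complex manifolds on which the normalized Chern-Ricci flow can converge to a smooth form with one-dimensional kernel at every point. Either the canonical bundle is semiample, or the manifold fibers over a K\"ahler-Einstein orbifold with fibers that come from a number field. Up to finite covers, these fibers are Oeljeklaus-Toma manifolds or even-dimensional analogues of the Inoue surfaces $S^+$. In particular, in odd dimension and algebraic dimension zero, the manifold is finitely covered by an Oeljeklaus-Toma manifold.
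\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a compact connected complex manifold of dimension $n\geq2$. The normalized Chern-Ricci flow of Gill \cite{gill} and Tosatti-Weinkove \cite{tw} is the equation
\begin{equation}\label{crf}
\frac{\partial}{\partial t}\omega=-\ric(\omega)-\omega,\qquad \ric(\omega)=-\ddb\log\det\omega,
\end{equation}
for Hermitian metrics on $M$. Its solutions exist for all time exactly when $K_M$ is nef. One of the main reasons to study it is the hope that its limits reveal the structure of non-K\"ahler manifolds (see \cite{survey}).

On a K\"ahler manifold, the abundance conjecture says that a nef canonical bundle is semiample (see \cite{oai} for a recently announced numerical form). The directions collapsed by the flow are then tangent to a fibration. Abundance fails on Inoue surfaces \cite{inoue} and on Oeljeklaus-Toma (OT-) manifolds \cite{ot}, but the flow still converges there. Fang, Tosatti, Weinkove and Zheng \cite{ftwz} proved this on Inoue surfaces after a conformal change of the initial metric, and Angella and Tosatti \cite{at} proved it for all Gauduchon metrics. Zheng \cite{zheng} extended \cite{ftwz} to OT-manifolds with one complex place, and found a flat torus as the Gromov-Hausdorff limit. For other OT-manifolds see \cite{fv}. In \cite{ftwz,at,zheng}, as on the elliptic bundles of \cite{twy}, the limit is a smooth semipositive form of rank $n-1$.

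These works start from a known manifold and find the limit. In this paper we go in the other direction and recover the manifold from the limit.

\begin{defn}
We say that $M$ has \emph{corank one} if it carries a Hermitian metric whose Chern-Ricci form is nonpositive and has rank $n-1$ at every point.
\end{defn}

\begin{prop}\label{equiv}
$M$ has corank one if and only if some solution of \eqref{crf} converges uniformly, as $t\to\infty$, to a smooth form of constant rank $n-1$.
\end{prop}

By a \emph{Seifert fibration} we mean the quotient map of a holomorphic foliation with compact leaves and finite holonomy. We write $\h$ for the upper half plane and $\mathbb B^2$ for the unit ball of $\C^2$.

\begin{thm}\label{main}
Let $M$ have corank one. Then there is a Seifert fibration $p:M\to\Sigma$ onto a compact K\"ahler-Einstein orbifold of negative Ricci curvature, possibly a point, such that one of the following holds.
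\begin{enumerate}
\item[(i)] The fibers are elliptic curves and $K_M$ is semiample.
\item[(ii)] There is a number field $K$ with $s\geq1$ real places and one complex place such that every fiber has a finite unramified cover which is an OT-manifold of $K$.
\item[(iii)] There are a totally real field $k$ of degree $r+1\geq 1$ and a quadratic extension $F$ of $k$ with exactly two real places, such that every fiber has universal cover $\h\times(\mathbb B^2)^r\times\C$. Up to finite index, its fundamental group is an extension of the unit group of $F$ by a lattice in a product of $r+1$ three-dimensional Heisenberg groups.
\end{enumerate}
In cases \textup{(ii)} and \textup{(iii)} the Kodaira dimension of $M$ is $-\infty$.
\end{thm}

Every $K$ as in (ii) and every $F/k$ as in (iii) occurs; see Section \ref{secfol}. For $r=0$ the fibers in (iii) are Inoue surfaces $S^\pm$.

\begin{cor}\label{cor}
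Let $M$ have corank one.
\begin{enumerate}
\item[(i)] If $M$ has algebraic dimension zero, then $\Sigma$ is a point. If moreover $n$ is odd, then $M$ is finitely covered by an OT-manifold with one complex place.
\item[(ii)] If $b_1(M)=0$, or if $M$ has a balanced metric, then $K_M$ is semiample.
\end{enumerate}
\end{cor}

We also obtain the possible collapsed limits.

\begin{thm}\label{gh}
Let a solution $\omega(t)$ of \eqref{crf} converge uniformly to a smooth form $\omega_\infty$ of constant rank $n-1$, with $\omega(t)\geq(1-o(1))\omega_\infty$. Then $(M,\omega(t))$ converges in the Gromov-Hausdorff sense. The limit is homeomorphic to a finite quotient of $\Sigma'\times\T^s$, where $\Sigma'$ is a finite orbifold cover of $\Sigma$. Here $s=0$ in case \textup{(i)} and $s=r+1$ in case \textup{(iii)}. Such solutions exist on every manifold of corank one.
\end{thm}

For surfaces, Theorem \ref{main} follows from the Kodaira classification and Bogomolov's theorem \cite{teleman}. No such classification is available for $n\geq3$, and we assume nothing about the symmetries, the fundamental group or the universal cover of $M$. The closest results we know are those of Wu and Zheng \cite{wz} on the Ricci kernel of nonpositively curved K\"ahler manifolds, and of Claudon and Touzet \cite{ct} on homologically orientable K\"ahler foliations of negative Ricci curvature. The foliations in (ii) and (iii) are not homologically orientable. We use the constancy of the rank throughout, and we do not describe the moduli of the fibers in (iii).

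The proof has three steps. In Section \ref{secfol} we show that the kernel of the limit is a holomorphic foliation with flat leaves, and we attach holomorphic periods to these leaves even when they are not compact. In Section \ref{secke} the periods lead to a transverse K\"ahler-Einstein metric. To this metric we apply the integral argument of B\"ohm and Lafuente \cite{bl} for Einstein manifolds with nilpotent symmetry (see also \cite{nt}), adapted to foliations and to singular orbits. In Section \ref{secclass} the number fields are read off from the boundary of a convex domain.

\section{Oeljeklaus-Toma manifolds and the null foliation}\label{secfol}
We begin with the models. Every smooth volume form is the volume form of a Hermitian metric, so it is enough to give volume forms.

Let $K$ have real embeddings $\sigma_1,\dots,\sigma_s$ and one pair of complex embeddings $\sigma_{s+1},\overline\sigma_{s+1}$. Let $U$ be a group of totally positive units of rank $s$. Through $\sigma_1,\dots,\sigma_{s+1}$ the group $U\ltimes O_K$ acts affinely on $\h^s\times\C$, and the quotient is an OT-manifold \cite{ot}. With $y_j=\im w_j$, the Euclidean volume form divided by $y_1\cdots y_s$ is invariant. So the quotient has corank one.

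Now let $F/k$ be as in Theorem \ref{main}(iii). Denote its real embeddings by $\sigma,\sigma'$ and its complex places by $\sigma_1,\dots,\sigma_r$. The bracket $\Lambda^2_kF\cong k$ makes $F\oplus k$ a rational Lie algebra. The corresponding real group is a product $H_0\times\dots\times H_r$ of Heisenberg groups, and it has a lattice $\Gamma$ invariant under the units of $F$. Let $H_0$ act on $\h\times\C$ by
\[
(w_0,z)\mapsto(w_0+a,\ z+a'w_0+a''),\qquad a,a',a''\in\R.
\]
For $j\geq1$ let $H_j$ act by Heisenberg translations on $\mathbb B^2=\{y_j:=\im w_j-|b_j|^2>0\}$. A unit $u$ with $\sigma(u)>0$ acts by multiplying $w_0,z,b_j,w_j$ by $\sigma(u)$, $\sigma(u)\sigma'(u)$, $\sigma_j(u)$, $|\sigma_j(u)|^2$. Let $U$ be a torsion-free group of such units of finite index. By Dirichlet's theorem $U\ltimes\Gamma$ acts freely, properly and cocompactly. With $y_0=\im w_0$, the Euclidean volume form divided by $y_0^2y_1\cdots y_r$ is invariant. So this quotient also has corank one.

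From now on we fix a Hermitian metric $\omega$ on $M$ such that $\theta=-\ric(\omega)$ is semipositive of rank $n-1$. Since $\theta$ is closed, its kernel is a smooth foliation $\F$ by complex curves. Define a metric $h$ on $T\F$ by $\omega^n=\theta^{n-1}\wedge h$. An object is \emph{basic} if it comes from the local leaf spaces. Curvature, Laplacians and the like of basic objects are computed on those spaces.

\begin{lem}\label{hol}
The foliation $\F$ is holomorphic. There are holomorphic charts $(w,z)\in\C^{n-1}\times\C$ in which the leaves are $\{w=\mathrm{const}\}$ and $h=e^{f(w)}|dz|^2$.
\end{lem}
\begin{proof}
We use the twist of a Monge-Amp\`ere foliation (cf. \cite{bk}). On the universal cover $L$ of a leaf, the Bott connection trivializes the real normal bundle $Q$, and $\theta$ is a constant symplectic form on it. Since $[T^{0,1}M,T^{0,1}M]\subset T^{0,1}M$, the Lagrangian subbundle $Q^{0,1}\subset Q\otimes\C$ is holomorphic. It defines a holomorphic map $\Phi$ from $L$ to the Siegel upper half space, and the determinant of the conormal bundle has curvature $-\ddb\log\det\im\Phi\geq0$. As $K_M$ is flat along $L$, the complete metric $h$ has nonnegative Gauss curvature. Hence $L$ is $\C$ or $\mathbb P^1$, and $\Phi$ is constant. The complex structure therefore descends to the local leaf spaces, that is, $\F$ is holomorphic.

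In a holomorphic foliated chart we have
\begin{equation}\label{adj}
\theta=-\ric(\theta)+\ddb\log|\partial_z|_h^2 .
\end{equation}
So the last term is basic, and $|\partial_z|^2_h=e^{f(w)}|q|^2$ with $q$ holomorphic. Replace $z$ by a primitive of $q\,dz$.
\end{proof}

Let $P\to M$ be the $U(n-1)\times U(1)$-bundle of unitary frames of $Q$ and of $T\F$. Both Chern connections are basic, so $\F$ lifts to a transversely parallelizable foliation of $P$. The frame of $T\F$ defines a locally free action of $\C$ on $P$ whose orbits are the lifted leaves. Molino's structure theory \cite[Chapters 4 and 5]{molino} gives the following.
\begin{itemize}
\item The leaf closures in $P$ are the fibers of a fibration $P\to W$ over a compact manifold, which is locally trivial together with the foliation.
\item For a fiber $Z$, with $\Gamma=\pi_1(Z)$, there are a simply connected Lie group $G$, a homomorphism $\Gamma\to G$ with dense image, and an equivariant fibration $\tilde Z\to G$ whose fibers are the leaves.
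\item The infinitesimal left translations of $G$ form a local system $\fg$ of Lie algebras on $M$. Its sections are basic holomorphic Killing fields, together with lifts to $T\F$ preserving the metric and the connection. They preserve every global basic tensor.
\end{itemize}
By Carri\`ere's theorem \cite{carriere}, $\fg$ is nilpotent when the leaves have polynomial growth, and here they are flat. We write $\fz$ for the center of $\fg$ and $\fg'=[\fg,\fg]$. For $\xi\in\fg$, let $|\xi|$ be its transverse length on $M$. Let $\|\xi\|$ be its transverse length on $P$; this is a basic metric on the bundle $\fg$, and $|\xi|\leq\|\xi\|$.

\begin{lem}\label{nil}
There are a local system $\fn$ of nilpotent Lie algebras on $M$, defined over $\Q$ and with an invariant lattice, and a local system of two-dimensional ideals $\fv\subset\fn$, such that $\fg=\fn/\fv$. No proper rational subspace of $\fn$ contains $\fv$.
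\end{lem}
\begin{proof}
As $G$ is contractible, $\tilde Z\to G$ is a principal $\C$-bundle and $Z$ is aspherical. The kernel of $\Gamma\to G$ acts on each fiber as a discrete group of translations. If it has rank two, then $Z$ is a torus. If it has rank one, its generator is translation by a continuous function $G\to\C^*$. The square of this function is $\Gamma$-invariant, so the function is constant and the kernel is central. In all cases $\Gamma$ is finitely generated, torsion-free and nilpotent.

Let $N$ be its Malcev completion. Then $\dim N=\dim Z$, and $\Gamma\to G$ extends to a surjection $N\to G$ with kernel $V\cong\R^2$. The groups $\pi_1(Z,q)$, $q\in P$, form a local system which is equivariant under the structure group. So the Lie algebras of $N$ and $V$ form local systems on $M$. The smallest rational subspace containing $\fv$ is an ideal, and it is all of $\fn$ because $\Gamma V$ is dense in $N$.
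\end{proof}

The next lemma replaces the period lattice of an elliptic fibration.

\begin{lem}\label{period}
There is a real linear bundle isomorphism $\Pi:\fv\to T\F$ which sends flat sections to holomorphic vector fields that are parallel along the leaves.
\end{lem}
\begin{proof}
Let $W_0\subset W$ be a small ball, and let $\tilde P_0$ be the universal cover of $P|_{W_0}$. Both $\tilde P_0$ and $W_0\times N$ are affine bundles over $W_0\times G$. A partition of unity gives a smooth $\Gamma$-equivariant map $e:W_0\times N\to\tilde P_0$ over $W_0\times G$, and also such a map in the opposite direction. Give $N$ a left-invariant metric and shrink $W_0$. By cocompactness, $e$ has bounded differential and is a quasi-isometry on each fiber. Put
\[
\Pi_q(v)=\lim_{R\to\infty}\frac{e(\exp(Rv)q)-e(q)}{R}\in\C,\qquad q\in W_0\times N,\ v\in\fv .
\]

The limit exists for the following reason. The right action of $V$ on $\Gamma\backslash N$ is uniquely ergodic, because an invariant measure gives a Radon measure on $G$ that is invariant under a dense subgroup. The difference quotients are uniformly Lipschitz in $v$, and by unique ergodicity their differentials converge weakly to a constant. Thus
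\begin{equation}\label{pi}
\Pi_q=A\circ\mathrm{Ad}_{q^{-1}},
\end{equation}
where $A:\fv\to\C$ is the mean over $\Gamma\backslash N$ of the left-trivialized fiber derivative of $e$. The map $A$ depends smoothly on the point of $W_0$. It is invertible since $e$ is a quasi-isometry on fibers. Two choices of $e$ are at bounded distance along the fibers, so $\Pi$ does not depend on $e$. It is therefore equivariant under the structure group of $P$. It descends to an isomorphism $\fv\to T\F$, which is parallel along the leaves.

Take a transversal $T=\{z=0\}$ in a chart of Lemma \ref{hol}. The transitions between these charts are affine in $z$, so the leafwise exponential $E:T\times\C\to M$ is holomorphic. Lift $T$ smoothly to $\tilde P_0$, and choose $q(w)\in W_0\times N$ smoothly with the same image in $W_0\times G$. The projection of $e(\exp(Rv)q(w))$ to $M$ has the form $E(w,z_R(w))$, and its $w$-derivative is bounded independently of $R$. The antiholomorphic part of this derivative is $dE(\partial_z)\overline\partial z_R$, and $|dE(\partial_z)|_h^2=e^{f(w)}$. Hence $\overline\partial(z_R/R)\to0$. Since $(z_R/R)\partial_z$ converges boundedly to $\Pi(v)$ on $T$, the field $\Pi(v)$ is holomorphic.
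\end{proof}

For an oriented flat basis $v_1,v_2$ of $\fv$, write $\Pi(v_2)=\tau\Pi(v_1)$. Then $\tau:\tilde M\to\h$ is holomorphic, basic and equivariant. It is $\fg$-invariant when $\fv$ is central, by \eqref{pi}. The form $\alpha=-\ddb\log\im\tau\geq0$ is defined on $M$.

For a real local system $\fe$, let $\chi_\fe:\pi_1(M)\to\R$ be $\log|\det|$ of its monodromy. A \emph{weight} of $\fe$ is a function $\log|e_1\wedge\dots\wedge e_p|$ on $\tilde M$, where $(e_i)$ is a flat frame and the norm is a smooth basic metric on $\det\fe$ over $M$. Rational subquotients of $\fn$ have $\chi=0$.

If $\fv$ is central, then $\fn$ is abelian by Lemma \ref{nil}. We call this the \emph{abelian case}, and the other one the \emph{Heisenberg case}.

\begin{lem}\label{heis}
In the Heisenberg case $\fv$ has a basis $Y,Z_0$ with $[\fn,\fv]=\R Z_0$. The line $\C Z_0$ has finitely many conjugates $\C Z_0,\dots,\C Z_r$ under $\mathrm{Aut}(\C)$. They are central and span $[\fn,\fn]_\C$. If $\mathfrak c$ is the center of $\fn$, then
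\[
(\fn/\mathfrak c)_\C=\fp_0\oplus\dots\oplus\fp_r,\qquad[\,\cdot\,,\cdot\,]=\sum_j\Omega_jZ_j,
\]
where $\Omega_j$ is a symplectic form on $\fp_j$, and all $\fp_j$ have the same dimension $2m$. Moreover $(\fg/\fz)_\C=\bigoplus_{j\geq1}\fp_j$, $\dim\fg'\leq r$, and
\begin{equation}\label{char}
\chi_{\R Z_0}=-\chi_{\fg'},\qquad\chi_{\fg/\fz}=m\chi_{\fg'}.
\end{equation}
\end{lem}
\begin{proof}
By nilpotency $[\fn,\fv]$ is a central line. For each conjugate line $L$ let $\mathfrak q_L=\{x\in\fn_\C:[x,\fn_\C]\subset L\}$. The sum of these spaces is defined over $\Q$ and contains $\fv$, so it is $\fn_\C$. Distinct $\mathfrak q_L$ commute. Hence the nonzero spaces $\mathfrak q_L/\mathfrak c_\C$ are independent, and the bracket is nondegenerate on each of them. These are the $\fp_j$. Since $\fv\cap\mathfrak c=\R Z_0$, we have $\fg'=[\fn,\fn]/\R Z_0$ and $\fz_\C=\mathfrak q_{\C Z_0}/\fv_\C$. Finally $\chi_{\fg/\fz}=-\chi_{\fp_0}=-m\chi_{\R Z_0}$.
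\end{proof}

Let $g$ be a basic K\"ahler metric whose K\"ahler form is the curvature of a basic line bundle on which $\fg$ acts, for instance $\theta$. The action gives a moment map. This is a global basic section $\mu$ of $\fg^*$ such that
\begin{equation}\label{moment}
\nabla\mu_\xi=J\xi,\qquad\la J\xi,\eta\ra=\mu_{[\eta,\xi]}\qquad(\xi,\eta\in\fg).
\end{equation}
In particular $J\fz$ is orthogonal to the orbits of $\fg$.

\begin{lem}\label{generic}
The evaluation map $\fg\to Q$ is injective outside a proper analytic subset of $M$.
\end{lem}
\begin{proof}
If $\xi(x)=0$, then $\mathrm{ad}\,\xi$ is both nilpotent and skew for $\|\cdot\|_x$, so $\xi\in\fz$. Since $J\fz\perp\fz$, the set in question is where a basis of $\fz$ becomes linearly dependent over $\C$. This set is analytic.

Suppose that $\xi(x)=0$ at a point where the orbits have maximal dimension. The flow of $\xi$ acts trivially on the tangent space of the orbit, since $\xi$ is central. It acts trivially on the normal space, since it preserves the nearby orbits. So the Killing field $\xi$ vanishes, and its lift rotates $T\F$ at a constant speed. By \eqref{pi} this rotation is unipotent. Hence $\xi=0$.
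\end{proof}

We shall need integration by parts. Let $g$ be a basic metric and let $-u$ be a weight of $\fg$. The function $u$ is $\fg$-invariant because $G$ is unimodular. On the local leaf spaces of $P$, divide $e^u$ times the transverse volume by the Haar measure of a flat frame of $\fg$. The result is a global smooth positive density $\nu$ on $W$, which we normalize to have mass one. Basic functions descend to $W$. The horizontal lift of a basic vector field $X$ commutes with $\fg$ and projects to $W$. By unimodularity its divergence with respect to $\nu$ is $\mathrm{div}X+Xu$. Thus
\begin{equation}\label{stokes}
\int(\mathrm{div}X+\la X,\nabla u\ra)\,d\nu=0.
\end{equation}

\section{The transverse K\"ahler-Einstein metric}\label{secke}
Let $\fa\subset\fz$ be a local subsystem. By a trajectory of a transverse field we mean an integral curve of its lift orthogonal to $\F$. For $x\in\tilde M$, let $\cC_x\subset\fa$ be the set of $y$ such that the trajectory of $Jy$ from $x$ exists for time one. This set is open, and it is locally constant along the leaves.

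The fields $Jy$ commute, and they lift to $K_M^{-1}$. Take a basic holomorphic frame of $K_M^{-1}$ over a small transversal ball $T$. Transport its value at $x\in T$ by the time-one flow of $Jy$, and let $\phi(x,y)$ be the logarithm of the squared norm of the result.

\begin{lem}\label{tube}
The tube $\{(x,w)\in T\times\fa_\C:\im w\in\cC_x\}$ is pseudoconvex, and $\phi(x,\im w)$ is plurisubharmonic on it. Each $\cC_x$ is convex, and $\cC_{x'}=\cC_x-y$ for $x'=\exp(Jy)x$.
\end{lem}
\begin{proof}
The complexified flow is holomorphic and the real flow preserves the norm. So $\ddb\phi$ is the pullback of $\theta$. In particular $\frac{d^2}{dt^2}\phi(x,t\xi)$ is a positive constant times $|\xi|^2$, measured along the trajectory.

Suppose that the trajectory of $J\xi$ has a finite maximal time $t_0$. Along it we have
\begin{equation}\label{ode}
\Big|\frac d{dt}\log\|\xi\|\Big|\leq C|\xi|\leq C\|\xi\|,
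\end{equation}
and $\|\xi\|$ is unbounded. Hence $\|\xi\|\geq1/(C(t_0-t))$, and then
\[
\int_0^t|\xi|\geq -C^{-1}\log(t_0-t)-C'.
\]
The Cauchy-Schwarz inequality now gives $\int_0^{t_0}(t_0-t)|\xi|^2dt=\infty$, so $\phi(x,t\xi)\to\infty$ as $t\to t_0$. As $\phi$ is convex along rays, it tends to $\infty$ at every boundary point of the tube over $T$. Also $\phi\geq-C(1+\|y\|)$. Adding $|w|^2$ and an exhaustion of $T$, we get a plurisubharmonic exhaustion of the tube. A connected pseudoconvex tube is convex, and the last assertion follows from convexity and commutativity.
\end{proof}

\begin{lem}\label{nef}
For every $\delta>0$, $\fa$ has a weight $\ell$ with $\ddb\ell\geq-\delta\theta$.
\end{lem}
\begin{proof}
For $\lambda\in\fa^*$ put $\phi_\lambda(x)=\inf_{y\in\cC_x}(\phi(x,y)-\lambda(y))$. By Lemma \ref{tube} and Kiselman's minimum principle \cite{kiselman}, $\phi_\lambda$ is plurisubharmonic on $T$ or identically $-\infty$. Define
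\[
\psi_\varepsilon(x)=\log\int_{\fa^*}e^{\varepsilon(\phi_\lambda(x)-\phi(x,0))}d\lambda,
\]
where $d\lambda$ is determined by a flat frame. By \eqref{ode}, $\phi(x,y)-\phi(x,0)$ is defined and bounded on a ball $\|y\|_x\leq c$. So $\phi_\lambda(x)-\phi(x,0)\leq C-c\|\lambda\|_x$, and the integral converges locally uniformly. Thus $\psi_\varepsilon+\varepsilon\phi(\cdot,0)$ is plurisubharmonic or identically $-\infty$.

By Lemma \ref{generic} there is $x_1\in T$ at which $\phi(x_1,\cdot)$ is strictly convex near $0$. Hence there is a simplex in $\fa^*$ with nonempty interior whose vertices $\lambda_i$ satisfy $\phi_{\lambda_i}(x_1)>-\infty$. Since $\phi_\lambda$ is concave in $\lambda$, we have locally
\[
\psi_\varepsilon\geq\varepsilon\sum_i\phi_{\lambda_i}-C_\varepsilon.
\]
So $\ddb\psi_\varepsilon\geq-\varepsilon\theta$, and the Lelong numbers of $\psi_\varepsilon$ are at most $C\varepsilon$. The function $\psi_\varepsilon$ does not depend on the frame of $K_M^{-1}$. For any weight $\ell_0$ of $\fa$, the difference $\psi_\varepsilon-\ell_0$ is a basic function on $M$.

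Now smooth $\psi_\varepsilon-\ell_0$ by convolution with the exponential map of $\theta$. This operation is local and commutes with isometries, so it preserves basic functions. By Demailly \cite[Sections 8 and 9]{demailly}, as the radius tends to zero the loss of positivity is at most a fixed constant times the largest Lelong number, plus $o(1)$. Take $\varepsilon$ and then the radius small.
\end{proof}

\begin{prop}\label{ke}
There is a basic K\"ahler metric $g$ with $\ric(g)=-g$.
\end{prop}
\begin{proof}
The Aubin-Yau theorem holds for basic objects in the following form. If $\eta$ is a closed basic real $(1,1)$-form and $-\ric(\theta)+\eta+\ddb f>0$ for a basic $f$, then there is a basic K\"ahler form $\theta'$ with $\ric(\theta')=-\theta'+\eta$. Indeed, the a priori estimates in the negative case are local or follow from the maximum principle. The linearized operator is Fredholm on basic functions \cite{elkacimi}. It has index zero, since up to lower order terms it is a multiple of the $\nu$-symmetric operator $\Delta+\la\nabla u,\nabla\cdot\ra$. It is injective by the maximum principle.

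In the Heisenberg case, $-\log|\Pi(Z_0)|_h$ is a weight of $\fg'$ by \eqref{char}. Since $\Pi(Z_0)$ is a holomorphic frame of $T\F$, \eqref{adj} and Lemma \ref{nef} show that we may take $\eta=0$.

In the abelian case, $\ell=-\log(|\Pi(v_1)|_h^2\,\im\tau)$ is a weight of $\fg$, because $\chi_\fg=-\chi_\fv$. Equation \eqref{adj} reads $-\ric(\theta)+\alpha=\theta+\ddb\ell$. By Lemma \ref{nef} we may take $\eta=\alpha$, and then $\ric(\theta')\geq-\theta'$. The form $2\alpha$ is the pullback of the K\"ahler-Einstein metric of $\h$. The Chern-Lu inequality, at a maximum point of the basic function $\tr_{\theta'}\alpha$, gives $2\alpha\leq\theta'$. So $-\ric(\theta')=\theta'-\alpha>0$, and now we may take $\eta=0$.
\end{proof}

All transverse notions, including $\mu$, refer to $g$ from now on. Let $\cV$ be the tangent space to the orbits of $\fg$, and $\cH=\cV^\perp$. Where the action is locally free we identify $\cV$ with $\fg$, and we let $\cP$ be the orthogonal complement of $\fz$ in $\cV$. For $X\in\cH$ define $S_X:\cV\to\cV$ by
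\[
\la S_X\xi,\eta\ra=\la\nabla_X\xi,\eta\ra=\tfrac12X\la\xi,\eta\ra .
\]
Put $c=\frac{m+1}{m+2}$, with $m=1$ in the abelian case. Let $B$ be the symmetric operator with eigenvalues
\[
0\ \text{on }\cH,\qquad c\ \text{on }\cP,\qquad1\ \text{on }\fz\cap(\fg')^\perp,\qquad2c\ \text{on }\fg'.
\]
The proof of the next proposition follows the scheme of \cite{bl}.

\begin{prop}\label{rigid}
The map $\fg\to Q$ is injective everywhere, and $\dim\fg'=r$ in the Heisenberg case. For $X\in\cH$ and $\xi\in\fg$ we have $\nabla_X\xi=S_X\xi$, and $S_X$ commutes with $B$. There is a weight $-u$ of $\fg$ with $\nabla^2u=-B$.
\end{prop}
\begin{proof}
Let $-u_0$ be a weight of $\fg$. By the Krein-Rutman theorem the operator $f\mapsto e^{-u_0}\Delta(e^{u_0}f)$ has a positive basic eigenfunction $f_0$. Its eigenvalue is zero by \eqref{stokes}. So $u=u_0+\log f_0$ satisfies $\Delta u=-|\nabla u|^2$. We integrate against the measure $\nu$ of this $u$. Applying \eqref{stokes} to $f\nabla u$ and to $\nabla f$, we get
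\begin{equation}\label{two}
\int\la\nabla f,\nabla u\ra=0,\qquad\int\Delta f=0
\end{equation}
for every basic function $f$ on $M$. Bochner's formula and \eqref{two}, with $f=|\nabla u|^2$, give
\[
I:=\int|\nabla^2u|^2=\int|\nabla u|^2=-\int\Delta u .
\]

For $\fe\in\{\fg,\fz,\fg'\}$ let $\ell_\fe=\frac12\log\det\la\xi_i,\xi_j\ra$, where $(\xi_i)$ is a flat frame of $\fe$. We compute at a point where the action is locally free and the $\xi_i$ are orthonormal. Since $[\xi_i,\nabla u]=0$,
\begin{equation}\label{grad}
\la\nabla\ell_\fe,\nabla u\ra=\tr_\fe\nabla^2u .
\end{equation}
Bochner's formula for Killing fields gives
\[
\Delta\ell_\fe=\dim\fe+\sum_i|\nabla\xi_i|^2-\frac12\sum_{i,j}|\nabla\la\xi_i,\xi_j\ra|^2 .
\]
The analogous formula holds on the orbit, where $\ell_\fe$ is constant. It shows that the purely vertical terms add up to $\tr_\fe\ric^\cV$, where $\ric^\cV$ is the Ricci tensor of the orbit. With $X$ running over an orthonormal basis of $\cH$, we obtain
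\begin{equation}\label{lap}
\Delta\ell_\fe=\dim\fe+\tr_\fe\ric^\cV+\sum_{i,X}\Big(|(\nabla_X\xi_i)^\cH|^2+2|(S_X\xi_i)^{\perp\fe}|^2\Big).
\end{equation}

Set $\ell=c\,\ell_\fg+(1-c)\ell_\fz+(2c-1)\ell_{\fg'}$. The three coefficients are positive, and $B$ is the same combination of the three orthogonal projections. For a left-invariant metric on a two-step nilpotent group, the traces of the Ricci tensor on $\cP$, $\fz\cap(\fg')^\perp$ and $\fg'$ are $-\frac12|[\,,]|^2$, $0$ and $\frac14|[\,,]|^2$. So $\tr(B\,\ric^\cV)=0$, and \eqref{lap} gives $\Delta\ell\geq\tr B$. The function $\ell$ is locally bounded above, and the set excluded in Lemma \ref{generic} is polar. Hence $\ell\in W^{1,1}_{\rm loc}$, and the inequality holds everywhere in the sense of distributions.

Since $(c-1)m+2c-1=0$, \eqref{char} shows that $f=\ell+u$ is a function on $M$. The identities \eqref{two} hold for it in the sense of distributions on $W$. With \eqref{grad} they give
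\[
I=\int\Delta\ell\geq\tr B,\qquad\int\la B,\nabla^2u\ra=-I .
\]
Therefore
\[
0\leq\int|\nabla^2u+B|^2=\tr B^2-I\leq\tr B^2-\tr B .
\]
The right side is zero in the abelian case. In the Heisenberg case $\dim\cP=2mr$, so it equals $2c(2c-1)(\dim\fg'-r)\leq0$. Thus equality holds throughout. In particular $\nabla^2u=-B$ and $\Delta\ell=\tr B$. Then $f$ is harmonic, so $\ell$ is finite everywhere and the action is locally free. The remaining assertions express the vanishing of the last sum in \eqref{lap}.
\end{proof}

Let $\cW=(\cV+J\cV)^\perp$.

\begin{lem}\label{split}
We have $\nabla u\in J\fz$ and $J\cP=\cP$, so that $Q=\fz\oplus J\fz\oplus\cP\oplus\cW$. Moreover $\nabla_X\xi=0$ for $X\in\cW$ and $\xi\in\fz$.
\end{lem}
\begin{proof}
The field $R=J\nabla u$ commutes with $\fg$, so $\nabla_R\xi=\nabla_\xi R=-JB\xi$. By \eqref{moment}, $\la JB\xi,\eta\ra=c\la J\xi,\eta\ra$, which is skew in $\xi,\eta\in\fg$. Hence $R\la\xi,\eta\ra=0$. At a given point write $R=\zeta+R'$ with $\zeta\in\fg$ and $R'\in\cH$. Then
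\[
\mathrm{ad}\,\zeta+(\mathrm{ad}\,\zeta)^*+2S_{R'}=0 .
\]
The last term preserves the eigenspaces of $B$, whereas $\mathrm{ad}\,\zeta$ maps $\cP$ to $\fg'$ and kills $\fz$. So $\zeta\in\fz$ and $S_{R'}=0$. It follows that $\nabla_\xi R'=\nabla_{R'}\xi=0$. For $X\in\cH$ we have $\nabla_XR=0$, and $\cV$ is parallel along $X$, so $\nabla_XR'=0$. Thus $R'$ is parallel. It vanishes because $\ric=-g$.

For $\eta\in\cP$ we now have $-cJ\eta=\nabla_\zeta\eta$. If $X\in\cH$, then $\la\nabla_\zeta\eta,X\ra=-\la S_X\eta,\zeta\ra=0$. So $J\eta\in\cV$, and $J\eta\perp\fz$ by \eqref{moment}.

Finally let $X\in\cW$ and $\xi\in\fz$. Both $\nabla_X\xi$ and $J\nabla_X\xi=\nabla_{JX}\xi$ lie in $\fz$, so they vanish.
\end{proof}

\section{The classification}\label{secclass}
In this section $\cC_x\subset\fz$ is the convex set of Lemma \ref{tube} for $\fa=\fz$.

\begin{lem}\label{convex}
Let $\fa\subset\fz$ be a nonzero local subsystem.
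\begin{enumerate}
\item[(i)] The set $\cC_x$ contains no line, and $\chi_\fa\neq0$.
\item[(ii)] The endomorphisms of $\fa$ that commute with the monodromy are simultaneously diagonalizable over $\R$.
\item[(iii)] If $\fz=\bigoplus\fa_j$ as a local system, then $\cC_x$ is a product of convex subsets of the $\fa_j$.
\item[(iv)] There are a convex domain $\cC\subset\fz$ and a submersion $y:\tilde M\to\cC$ onto it, with $\cC_x=\cC-y(x)$ and $\ker dy=\cV\oplus\cW$ in $Q$. The map $y$ is equivariant for an affine action of $\pi_1(M)$ on $\cC$.
\end{enumerate}
\end{lem}
\begin{proof}
The norms $|\cdot|$ and $\|\cdot\|$ are now equivalent. Put $d_x(\xi)=\sup\{t:\pm t\xi\in\cC_x\}$. We claim that
\begin{equation}\label{comp}
C^{-1}\leq d_x(\xi)\,|\xi|_x\leq C .
\end{equation}
The lower bound follows from \eqref{ode}. For the upper bound we may assume that $|\xi|_x=1$ and $\mu_\xi(x)\geq0$. Along the trajectory of $J\xi$ we have $\frac d{dt}\mu_\xi=|\xi|^2\geq C^{-1}\mu_\xi^2$. So $\mu_\xi$ reaches a definite positive value in a definite time, and then blows up in bounded time. In particular $\cC_x$ contains no line.

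Let $y_0$ be a boundary point of $\cC_x\cap\fa$ with a unique supporting hyperplane $y_0+H$ in $\fa$. Let $x_\varepsilon=\exp(J(1-\varepsilon)y_0)x$. By \eqref{comp} and Lemma \ref{tube},
\begin{equation}\label{thin}
\varepsilon|\xi|_{x_\varepsilon}\to0\quad(\xi\in H),\qquad\liminf_{\varepsilon\to0}\varepsilon|\xi|_{x_\varepsilon}>0\quad(\xi\in\fa\setminus H).
\end{equation}
By convexity the sets $\fa\cap\cC_{x_\varepsilon}\cap(-\cC_{x_\varepsilon})$ stay bounded, and they lie in slabs of width $O(\varepsilon)$. Their volumes tend to zero. By \eqref{comp} the weights of $\fa$ are unbounded, which proves (i).

An endomorphism $A$ as in (ii) is defined on the compact manifold $M$, so $|A\xi|\leq C|\xi|$ everywhere. By \eqref{thin}, $AH\subset H$. So the normal covector of $H$ is an eigenvector of $A^*$. A closed convex set with interior is the intersection of its supporting half-spaces at such points $y_0$. As there are no lines, these normals span $\fa^*$. This proves (ii). Taking for $A$ the projections onto the $\fa_j$, we get (iii).

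The distribution $\cV\oplus\cW=(J\fz)^\perp$ is the common kernel of the forms $d\mu_\eta$, $\eta\in\fz$. For $\xi,\eta\in\fz$ the function $\la\xi,\eta\ra$ is constant along it, by Lemma \ref{split}. Since $\mathcal L_{J\xi}d\mu_\eta=d\la\xi,\eta\ra$, the flow of $J\xi$ preserves the distribution. Consider the trajectories that start on a path tangent to it. They have the same speed $|\xi|$ at each time, so they have the same maximal time. Thus $\cC_x$ is constant along $\cV\oplus\cW$. Along $J\fz$ it changes by translations, and these are unique because there are no lines. This proves (iv).
\end{proof}

\begin{lem}\label{orthant}
Suppose that the monodromy of $\fz$ is commutative, and let $s=\dim\fz$. In suitable coordinates $\cC=\R_+^s$, and $\pi_1(M)$ acts by positive diagonal matrices. The logarithms of these matrices span $\R^s$.
\end{lem}
\begin{proof}
By Lemma \ref{convex}(ii) and (iii), the monodromy is diagonal and $\cC$ is a product of intervals. By (i) these are half-lines, since an affine automorphism of a bounded interval has slope $\pm1$. Put their endpoints at $0$. As $M$ is compact and $y$ is onto, the translates of a compact set cover $\cC$.
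\end{proof}

We shall twice use the following remark. Let $\tilde M\to\h$ be holomorphic and equivariant for a group that fixes a point of $\h$, or fixes two points of $\partial\h$. Then the map is constant. Indeed, the distance to the point, or the harmonic measure of an arc between the two points, attains a maximum on $M$.

\begin{prop}\label{abel}
In the abelian case $\tau$ is constant and $\cW$ is parallel. If $\fg\neq0$, then $\fn_\Q$ is a number field $K$ with $s=\dim\fg$ real places and one complex place. The plane $\fv$ is the complex place, and the monodromy is a group of totally positive units of rank $s$.
\end{prop}
\begin{proof}
By Lemma \ref{split} the skew operators $\nabla\xi$, $\xi\in\fg$, kill $\cW$. So they take values in $\cV+J\cV$, which is therefore parallel. If $\fg=0$, then $\tau$ is equivariant for $SL_2(\Z)$ in an integral basis, so $j\circ\tau$ is constant. Assume from now on that $\fg\neq0$.

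We claim that a subgroup of index at most two fixes a line in $\fv_\C$. We may suppose that $\fv_\C$ is irreducible. By Lemma \ref{nil}, $\fn_\C$ is the sum of the conjugates of $\fv_\C$ under $\mathrm{Aut}(\C)$. So $\fg$ is a direct sum of irreducible local systems $\fa_j$. By Lemma \ref{convex}(ii) each $\fa_j$ is absolutely irreducible. Hence it has rank two, and its complexification is conjugate to $\fv_\C$. The factor of $\cC$ in $\fa_j$ contains no line, and it is unbounded because $\chi_{\fa_j}\neq0$. The monodromy permutes the one or two extreme rays of its recession cone. This proves the claim.

We pass to the corresponding cover to show that $\tau$ is constant. If the line is not real, the monodromy fixes a point of $\h$, and the remark applies. If the line is real, let $v_1$ span it. Then $f=\log\im\tau$ has a globally defined gradient, and $\Delta f=-|\nabla f|^2$. Since $\tau$ is holomorphic and $\fg$-invariant, and $\nabla u\in J\fg$, we have $\la\nabla f,\nabla u\ra=0$. Now \eqref{stokes} gives $\int|\nabla f|^2=0$.

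So $\tau$ is constant, and $\pi_1(M)$ acts on $\fv\cong\C$ by scalars. The $\Q$-algebra that it generates in $\mathrm{End}(\fn_\Q)$ acts faithfully on $\fv$, by Lemma \ref{nil}. It is therefore a number field $K\subset\C$, and $\fn_\Q=K^e$ for some $e$. The monodromy consists of units, and $K\neq\Q$ because $\chi_\fg\neq0$. By Lemma \ref{convex}(ii), only real places occur in $\fg$, and each occurs at most once. If $K\subset\R$, then $e\geq2$, and any other place would occur $e$ times in $\fg$. So the given place is complex. It does not occur in $\fg$, so $e=1$ and all other places are real. Lemma \ref{orthant} gives the rest.
\end{proof}

\begin{prop}\label{nonabel}
In the Heisenberg case $\cW$ is parallel, $m=1$, $\dim\fz=r+1$, and $\fn$ is a sum of $r+1$ three-dimensional Heisenberg algebras. There are fields $F/k$ as in Theorem \ref{main}\textup{(iii)} with $(\fn/[\fn,\fn])_\Q=F$, on which $\pi_1(M)$ acts by a group of units of rank $r+1$. Lemma \ref{orthant} applies, and its group of logarithms is discrete.
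\end{prop}
\begin{proof}
Let $k$ be the field of definition of the line $\R Z_0$. It has degree $r+1$. Since $\dim\fg'=r$, the $Z_j$ are independent. So $k$ acts on $[\fn,\fn]$ with eigenvectors $Z_j$, and this action commutes with the monodromy. By Lemma \ref{convex}(ii) for $\fa=\fg'$, the field $k$ is totally real. We may thus regard the $Z_j$ and $\fp_j$ as real.

The algebra generated by the monodromy in $\mathrm{End}((\fn/[\fn,\fn])_\Q)$ acts faithfully on the line of $Y$. So it is a number field $F$. Because $S_X$ commutes with $B$, the complement $\fz_1=\fz\cap(\fg')^\perp$ is a local subsystem. Hence the monodromy of $\fz=\fz_1\oplus\fg'$ factors through the units of $F$, and Lemma \ref{orthant} applies.

The rational subquotient $\mathfrak c/[\fn,\fn]$ embeds in $\fz_1$, so it is zero by Lemma \ref{convex}(i). Thus $\fz_1\cong\fp_0/\R Y$. Let $Y^\perp$ be the orthogonal of $Y$ for $\Omega_0$. The subsystem $Y^\perp/\R Y$ of $\fz_1$ has rank $2m-2$ and character $(m-1)\chi_{\R Z_0}=-(m-1)\chi_{\fg'}$. The characters of the eigenlines of $\fz$ are linearly independent by Lemma \ref{orthant}. Hence $m=1$ and $\dim\fz=r+1$.

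It follows that the monodromy group has rank at least $r+1$, so $[F:\Q]>r+1$. This degree divides $\dim\fn/[\fn,\fn]=2r+2$. So $(\fn/[\fn,\fn])_\Q=F$. The action of $k$ with eigenspaces $\fp_j$ commutes with $F$, so $k\subset F$.

By Lemma \ref{split}, $J$ induces a complex structure $J_x$ on $\fg/\fz\cong\cP_x$. It depends holomorphically on $x$, because it is determined by the kernel of the holomorphic map $\fg_\C\to Q^{1,0}$. It is invariant under the flows of $J\fz$, which are holomorphic and commute with $\fg$. By \eqref{moment} it preserves $\sum_{j\geq1}\mu_{Z_j}\Omega_j$, and the coefficients fill an open set along these flows. So $J_x$ preserves each $\Omega_j$, and hence each plane $\fp_j$. We get equivariant holomorphic maps $\tilde M\to\h$ with commutative semisimple monodromy. By the remark they are constant.

The monodromy therefore acts on $\fp_j$, $j\geq1$, by complex scalars. The embeddings of $F$ are distinct, so these scalars give $r$ complex places. The two places on $\fp_0$ are real, since $\R Y$ is invariant. The unit group of $F$ thus has rank $r+1$. A group of rank $r+1$ that spans $\R^{r+1}$ is discrete.

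Finally, the metric on $\fg/\fz$ is determined by $J_x$ and the $\mu_{Z_j}$, which are constant along $\cW$. With Lemma \ref{split} this gives $\nabla_X\xi=S_X\xi=0$ for $X\in\cW$ and all $\xi\in\fg$. So $\cW$ is parallel, as in Proposition \ref{abel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The fibration.} The preimage of the parallel distribution $\cV+J\cV$ is a holomorphic foliation $\mathcal G\supset\F$, which is transversely K\"ahler-Einstein with negative Ricci curvature. The leaf closures of $\F$ have constant dimension, so they form a compact Riemannian orbifold $O$. By Lemma \ref{orthant} and Propositions \ref{abel} and \ref{nonabel}, $\log y$ induces a submersion $O\to\R^s/\Lambda$, where $s=\dim\fz$ and $\Lambda$ is a lattice. Its fibers are tangent to $\cW$. They are compact orbifolds with negative Ricci curvature, so their isometry groups are finite.

Let $\xi_j$ be the coordinate basis of $\fz$. The fields $y_jJ\xi_j$ are globally defined. They generate an action of $\R^s$ on $O$ which covers the translations and maps fibers to fibers by holomorphic isometries. A finite-index subgroup of $\Lambda$ acts trivially. Hence
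\begin{equation}\label{product}
\text{a finite Galois cover of $O$ is a product }\Sigma'\times\T^s,
\end{equation}
and the leaves of $\mathcal G$, which are the preimages of the $\R^s$-orbits, are compact. Their holonomy is finite because $\mathcal G$ is Riemannian. Let $p:M\to\Sigma$ be the quotient by $\mathcal G$.

\emph{The case $\fg=0$.} The fibers are elliptic curves. As $\tau$ is constant, the monodromy of $\fv$ is finite, and $T\F$ is a torsion line bundle. So a power of $K_M$ is the pullback of a power of the orbifold canonical bundle of $\Sigma$, which is ample \cite{baily}. This is case (i).

\emph{The Kodaira dimension.} Suppose from now on that $\fg\neq0$. The norm of a pluricanonical section is subharmonic and bounded on the flat leaves of $\F$, hence constant on them. Its zero set is then analytic and $\fg$-invariant, so it is a union of fibers of $p$. On any other fiber $\theta$ would be $\ddb$-exact, semipositive and nonzero, which is impossible. So every such section vanishes.

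\emph{The universal cover of a fiber.} A fiber $L$ is a bundle over $\T^s$ whose fibers are leaf closures of $\F$. These are finitely covered by $Z$, since $\fg$ acts locally freely. The commuting flows of $\fg$ and $J\fz$ identify the leaf space $D$ of $\F$ in $\tilde L$ with $G\times\cC$. In the abelian case $D$ is the tube $\h^s$.

In the Heisenberg case the complex structure of $D$ is $G$-invariant. It takes $\fz$ to the translations of $\cC$, and it preserves $\cP$. The distribution $\cP=\cV\cap J\cV$ and its complex structure are invariant under these translations. By Proposition \ref{nonabel}, these data identify $D$ with
\[
\{y_0=\im w_0>0,\quad y_j=\im w_j\mp|b_j|^2>0,\quad 1\leq j\leq r\}.
\]
The pseudoconvexity in Lemma \ref{tube} means that $\ddb y_j\leq0$. So each sign is a minus, and $D=\h\times(\mathbb B^2)^r$.

In both cases $\Pi(v_1)$ makes $\tilde L\to D$ a holomorphic principal $\C$-bundle. It is trivial because $D$ is Stein. In the Heisenberg case we have now proved (iii).

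\emph{The fibers in the abelian case.} Up to finite index, $\pi_1(L)$ is an extension of a group $U$ of units of rank $s$ by a lattice $\Gamma\subset K$. In suitable coordinates it acts on $\h^s\times\C$ by
\[
\gamma(w,z)=\big(u_\gamma w+t_\gamma,\ \sigma_{s+1}(u_\gamma)z+c_\gamma(w)\big).
\]
Here $u_\gamma\in U$ acts on $w$ through the real embeddings, $t_\gamma\in\R^s$, and $c_\gamma$ is holomorphic. For $a\in\Gamma$ we have $u_a=1$ and $t_a=(\sigma_1(a),\dots,\sigma_s(a))$. It remains to make the $c_\gamma$ constant. We use Liouville's inequality, as is usual for Cousin groups (cf. \cite{at}).

Choose $\Gamma_0\subset\Gamma$ of rank $s$ such that $t(\Gamma_0)$ is a lattice in $\R^s$. The quotient $\h^s/\Gamma_0$ is Stein, so after a change $z\mapsto z+q(w)$ we have $c_a=0$ for $a\in\Gamma_0$. The other $c_a$, $a\in\Gamma$, are then periodic. Write $c_a=\sum_\kappa c_{a,\kappa}e_\kappa(w)$, where $e_\kappa(w)=e^{2\pi\sqrt{-1}\kappa\cdot w}$ and $\kappa$ runs over the dual lattice. Since $\Gamma$ is commutative,
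\[
c_{a,\kappa}(e_\kappa(t_b)-1)=c_{b,\kappa}(e_\kappa(t_a)-1)\qquad(a,b\in\Gamma).
\]
Fix finitely many generators of $\Gamma$. As $t(\Gamma)$ is dense, for each $\kappa\neq0$ one of them, $a=a(\kappa)$, has $\kappa\cdot t_a\notin\Z$. This number is an integer combination of fixed algebraic numbers. Liouville's inequality gives $|e_\kappa(t_a)-1|\geq C^{-1}(1+|\kappa|)^{-C}$. So the series
\[
\sum_{\kappa\neq0}\frac{c_{a(\kappa),\kappa}}{e_\kappa(t_{a(\kappa)})-1}\,e_\kappa(w)
\]
converges on $\h^s$. Subtracting it from $z$ makes $c_a$ constant for all $a\in\Gamma$.

Every $\gamma$ normalizes $\Gamma$. So $dc_\gamma$ is invariant under $t(\Gamma)$, and $c_\gamma$ is affine. The linear parts of the $\gamma$ form a commutative triangular group. The character $\sigma_{s+1}$ differs from $\sigma_1,\dots,\sigma_s$ on $U$, so a linear change of $z$ makes this group diagonal. Now all $c_\gamma$ are constant.

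The map $a\mapsto c_a$ is $U$-equivariant, and it is nonzero because the action is proper. Since $U$ generates $K$, it is a multiple of $\sigma_{s+1}$, and we rescale $z$ to make it equal to $\sigma_{s+1}$. Choose $\gamma_0$ with $u_0=u_{\gamma_0}\neq1$, and move its fixed point in $\R^s\times\C$ to the origin. Taking commutators with $\gamma_0$ shows that all translation parts lie in $(u_0-1)^{-1}\Gamma$. So the group has finite index in $U\ltimes(u_0-1)^{-1}\Gamma$. It therefore contains $U'\ltimes dO_K$, for some integer $d>0$ and some $U'$ of finite index in $U$. The quotient by this subgroup is an OT-manifold, and we are in case (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The orbifold $\Sigma$ is projective \cite{baily}, so it is a point if $M$ has algebraic dimension zero. The fibers in case (iii) have dimension $2r+2$. This proves (i).

In cases (ii) and (iii) of Theorem \ref{main}, $d\log y_j$ is a closed nowhere vanishing form on $M$, so $b_1(M)>0$. By Lemma \ref{tube}, $\ddb y_j\leq0$. So $-\ddb\log y_j$ is a nonzero, semipositive and $d$-exact form on $M$. By Stokes' theorem, no Hermitian metric on $M$ has a closed $(n-1)$-th power.
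\end{proof}

\begin{proof}[Proof of Proposition \ref{equiv} and Theorem \ref{gh}]
A solution of \eqref{crf} has the form
\[
\omega(t)=e^{-t}\omega_0-(1-e^{-t})\ric(\omega_0)+\ddb\varphi_t.
\]
Suppose that it converges uniformly to a smooth form $\omega_\infty$. By elliptic estimates $\omega_\infty=-\ric(\omega_0)+\ddb\varphi$ with $\varphi$ smooth. So $\omega_\infty=-\ric(e^{\varphi/n}\omega_0)$, and $M$ has corank one if this form has rank $n-1$.

Conversely, let $\theta$ and $h$ be as in Section \ref{secfol}. Extend $h$ to a semipositive form $\beta$ of rank one. Then $(\theta+e^{-t}\beta)^n=ne^{-t}\theta^{n-1}\wedge\beta$. So $\theta+e^{-t}\beta$ has Chern-Ricci form $-\theta$ and solves \eqref{crf}. It satisfies the hypotheses of Theorem \ref{gh}.

Now let $\omega(t)$ be as in Theorem \ref{gh}, and take $\theta=\omega_\infty$. Let $d_t$ be the distance of $\omega(t)$ and $d_\infty$ the pseudodistance of $\theta$. Uniform convergence gives $\limsup d_t\leq d_\infty$, and the lower bound gives $d_t\geq(1-o(1))d_\infty$. The $d_t$ are uniformly Lipschitz, so $d_t\to d_\infty$ uniformly. The continuous pseudodistance $d_\infty$ vanishes along leaves, hence along leaf closures. It is therefore the pullback of the distance that $\theta$ induces on the orbifold $O$. So $O$ is the Gromov-Hausdorff limit, and \eqref{product} completes the proof.
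\end{proof}

\end{document}
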